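\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\H{{\mathbb H}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\cU{{\mathcal U}}
\def\cA{{\mathcal A}}
\def\vol{{\rm vol}}
\def\eps{\varepsilon}
\title{Closed hyperbolic 3-manifolds: virtually cubical \\ in uniformly bounded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed hyperbolic 3-manifold has a finite cover which is homotopy equivalent to a compact non-positively curved cube complex of dimension at most $D_0$, where $D_0$ is a universal constant. No cover is needed when the injectivity radius is bounded below. If $M$ is closed and orientable, with injectivity radius at least $r$, then:
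\begin{description}
\item[(a)] $\pi_1M$ acts freely and cocompactly on a CAT(0) cube complex of dimension at most $D(r)$;
\item[(b)] The quotient has at most $C(r)\,\vol(M)$ cubes;
\item[(c)] The complex is dual to closed immersed quasi-Fuchsian surfaces in $M$, of total genus at most $C(r)\,\vol(M)$.
\end{description}
We use neither the Kahn--Markovic theorem nor mixing of the frame flow. The frame bundle is replaced by a finite set, on which permutations satisfy a surface relation up to a small error, and the error is then removed combinatorially.

The same construction produces a closed surface subgroup in every cocompact lattice of every non-compact, centre-free, connected simple Lie group.
\end{abstract}

{\footnotesize 2020 MSC. Primary: 57K32, 20F65; Secondary: 20F67, 22E40}

\section{Introduction}

A hyperbolic manifold can be exchanged for a polyhedron without losing its non-positive curvature. For closed manifolds, Charney--Davis--Moussong \cite{CDM} do this with a convex hull in Minkowski space, following Epstein--Penner \cite{EP}. For cusped manifolds, Aitchison \cite{Ai} flattens the Ford domain to obtain a complete piecewise Euclidean CAT(0) metric and a CAT(0) spine. These polyhedra have the least possible dimension, but the shapes of their cells vary with the manifold.

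Much more can be deduced when all cells are cubes. Aitchison and Rubinstein \cite{AR} studied 3-manifolds which are themselves non-positively curved cube complexes, and Li \cite{Li} showed that infinitely many closed hyperbolic 3-manifolds have no such cubing. The obstruction disappears if the dimension is allowed to grow. Using the surfaces of Kahn--Markovic \cite{KM} and Sageev's construction \cite{Sa1,Sa2}, Bergeron--Wise \cite{BW} proved that every closed hyperbolic 3-manifold group acts geometrically on some CAT(0) cube complex. This is the starting point for Agol's theorem \cite{Ag}.

What is lost is control of the dimension, which is the largest number of pairwise crossing lifts of the surfaces. Kahn--Markovic surfaces are made of long pairs of pants, whose length must be large in terms of the mixing rate of $M$, and the number of sheets through a unit ball grows accordingly. Nor does cubulability alone give a bound, as Jankiewicz \cite{Ja} showed for small cancellation groups. One hopes that some finite cover of $M$ has a cubing. To our knowledge it has not been shown that finite covers bring the dimension below any universal bound. We prove that they do.

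The proof constructs nearly geodesic surfaces which pass near every tangent plane, but have only boundedly many sheets in each unit ball. Such a surface can be encoded as an action of one fixed Fuchsian group on a finite set of frames. For a free group these actions come from the marriage theorem, as Bowen \cite{Bo} observed. The difficulty is the surface relation, which the approximating permutations satisfy only up to a small error.

We remove the error by making many sheets follow the same closed curves. Two sheets on the same curve can be exchanged at no cost, and a fixed number of rounds of such exchanges suffices to cancel the error. Every choice is local, which is why the bounds do not depend on the volume or the spectral gap of $M$.

This part of the argument works in a general Lie group, and we present it so. Surface subgroups of cocompact lattices were constructed in rank one by Hamenst\"adt \cite{Ha} and Kahn--Rao \cite{KR}. Kahn--Labourie--Mozes \cite{KLM} treated a large class of semisimple groups, which contains the complex groups but not, for example, $SL_3(\R)$. We treat all simple groups in the last section.

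\section{Acknowledgement}

Several ingredients are borrowed. Approximation of measure-preserving maps by permutations goes back to Lax \cite{La}, and its use to find subgroups of lattices to Bowen \cite{Bo}. Lemma \ref{cells} is a case of the equal-measure partitions of Gigante--Leopardi \cite{GL}. Building in advance a structure which can absorb any small error is the absorbing method of combinatorics \cite{RRS}. Lemma \ref{frag} uses the trick behind Whitehead's lemma in algebraic K-theory. The covering argument in Section \ref{sec:exist} is a form of a lemma of Neumann \cite{Ne}. Nearly geodesic surfaces with prescribed boundary were constructed, using mixing, by Liu--Markovic \cite{LM}. Section \ref{sec:cube} follows \cite{Sa2,BW}, with attention to constants.

\section{Preliminaries and notation}\label{sec:prelim}

Let $G$ be a connected unimodular Lie group, with a left-invariant Riemannian metric $d$ and Haar measure $\mu$. The closed ball of radius $t$ about the identity is $B(t)$. The main case is $G=PSL_2(\C)={\rm Isom}_+(\H^3)$.

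Let $\Gamma<G$ be a cocompact lattice and $X=\Gamma\backslash G$. Right multiplication by $g$ preserves the measure on $X$ and moves points by at most $d(1,g)$. It is Lipschitz, with a constant which is bounded for $g$ in compact sets.

\begin{defn}
$\Gamma$ is \emph{$r_0$-thick} if $d(\gamma h,h)>2r_0$ for all $h\in G$ and $1\ne\gamma\in\Gamma$. A constant is \emph{uniform} if it is the same for all $r_0$-thick lattices.
\end{defn}

Every cocompact lattice is $r_0$-thick for some $r_0>0$. For $t\le r_0$, the map $g\mapsto xg$ is then a measure-preserving bijection from $B(t)$ to the $t$-ball about $x\in X$. If $M=\Gamma\backslash\H^3$ has injectivity radius at least $r$, we may take $r_0$ to depend only on $r$, and $\mu(X)$ is a fixed multiple of $\vol(M)$.

Permutations act on the right, and the identity counts as an involution.

\begin{defn}
Let $\cS$ be a set with a map $z:\cS\to X$. A permutation $p$ of $\cS$ \emph{follows $g\in G$ within $\theta$} if $d(z(sp),z(s)g)\le\theta$ for all $s$. It is \emph{$\theta$-small} if it follows the identity within $\theta$.
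\end{defn}

If $p,p'$ follow $g,g'$ within $\theta$, then $pp'$ and $p^{-1}$ follow $gg'$ and $g^{-1}$ within $O(\theta)$. The constant depends only on a compact set containing $g,g'$.

\medskip
\noindent{\bf The model group.} Put $k=400$. Fix a compact orientable hyperbolic surface $\Sigma$ of genus one, with $k+1$ geodesic boundary components. Its fundamental group $\pi<PSL_2(\R)$ is free on $A_1,\dots,A_k,B_1,B_2$, with boundary elements $A_1,\dots,A_k$ and
$$C=A_1\cdots A_k[B_1,B_2].$$
Let $S_0$ be the reflection of $\H^2$ in the axis of $C$, and $S_j$ the reflection in the axis of $A_j$. The group $\Lambda<PGL_2(\R)$ generated by $\pi$ and these reflections is the orbifold group of $\Sigma$ with mirrored boundary. It acts properly and cocompactly on $\H^2$, and
\begin{equation}\label{pres}
\Lambda=\langle\,\pi,S_0,\dots,S_k \mid S_j^2=1\ (j\ge0),\ [S_0,C]=1,\ [S_j,A_j]=1\ (j\geq 1)\,\rangle .
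\end{equation}
Let $\cA$ consist of all $A_j^{\pm1}$, $B_i^{\pm1}$ and $S_j$. The index-two subgroup $\Lambda_0=\Lambda\cap PSL_2(\R)$ is the fundamental group of the double of $\Sigma$.

\begin{defn}
A homomorphism $\rho:\Lambda\to G$ is \emph{flexible} if the commutator map $G\times G\to G$ is a submersion at $(\rho(B_1),\rho(B_2))$.
\end{defn}

For semisimple $G$ this holds exactly when $\rho(B_1)$ and $\rho(B_2)$ have no common non-zero fixed vector in the Lie algebra \cite{Go}. Hence the inclusion $\Lambda<PGL_2(\R)<PSL_2(\C)$ is flexible. Under it, each $S_j$ acts on $\H^3$ as a half-turn.

\medskip
\noindent{\bf Walls.} A \emph{wall} in a set is a partition into two non-empty subsets. Two walls \emph{cross} if all four intersections of their sides are non-empty. Suppose that a group preserves a family of walls, and that any two points are separated by finitely many of them. Then \cite{Sa1,CN,Ni} the group acts on a \emph{dual} CAT(0) cube complex, with the following properties.
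\begin{itemize}
\item Points determine vertices equivariantly. The edge distance between two such vertices is the number of walls separating the points.
\item Hyperplanes correspond to walls, and the dimension is the supremum of the sizes of families of pairwise crossing walls.
\item A maximal cube is determined by the hyperplanes which meet it.
\end{itemize}

\section{Statement of results}

\begin{thm}\label{main}
For every $r>0$ there are constants $D(r)$ and $C(r)$ with the following property. Suppose $M$ is a closed orientable hyperbolic $3$-manifold with injectivity radius at least $r$. Then
\begin{itemize}
\item $\pi_1M$ acts freely and cocompactly on a CAT(0) cube complex $Y$ of dimension at most $D(r)$.
\item $Y/\pi_1M$ is a non-positively curved cube complex, homotopy equivalent to $M$, with at most $C(r)\vol(M)$ cubes.
\item $Y$ is dual to the lifts of finitely many closed immersed quasi-Fuchsian surfaces, of total genus at most $C(r)\vol(M)$.
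\end{itemize}
\end{thm}

\begin{cor}\label{virt}
There is a number $D_0$ such that every closed hyperbolic $3$-manifold has a finite cover homotopy equivalent to a compact non-positively curved cube complex of dimension at most $D_0$.
\end{cor}

\begin{thm}\label{lattice}
Every cocompact lattice in a non-compact, centre-free, connected simple Lie group contains an undistorted subgroup isomorphic to the fundamental group of a closed hyperbolic surface.
\end{thm}

Both theorems rest on the following one, which is proved in Sections \ref{sec:finite}--\ref{sec:exist}.

\begin{thm}\label{action}
Let $\rho:\Lambda\to G$ be flexible, and let $r_0,\eps>0$. There is $N_0$ such that, for every $r_0$-thick cocompact lattice $\Gamma<G$, there are a finite right $\Lambda$-set $\cV$ and a map $z:\cV\to X$ satisfying:
\begin{enumerate}
\item each $A\in\cA$ acts by a permutation following $\rho(A)$ within $\eps$;
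\item $z(\cV)$ is $\eps$-dense in $X$;
\item at most $N_0$ elements of $\cV$ map into any ball of radius $r_0$, and $|\cV|\le N_0\,\mu(X)$.
\end{enumerate}
\end{thm}

\section{Finite models of the frame bundle}\label{sec:finite}

Fix a small scale $\eta\le r_0$.

\begin{lem}\label{cells}
$X$ has a measurable partition into cells of diameter at most $\eta$, all of the same measure $\nu\ge\frac12\mu(B(\eta/20))$.
\end{lem}

\begin{proof}
Take a maximal $(\eta/10)$-separated set, with Voronoi regions $V_i$. Each region has measure at least $\nu_0=\mu(B(\eta/20))$, and lies within $\eta/10$ of its centre. Put $\nu=\mu(X)/\lceil\mu(X)/\nu_0\rceil$, so that $\nu_0/2\le\nu\le\nu_0$. Join two centres if they are within $\eta/5$. This graph is connected; choose a rooted spanning tree.

Work from the leaves to the root. At the vertex $i$ we hold $V_i$, together with any sets passed up by its children. Pass to the parent a subset of $V_i$, of measure less than $\nu$, so that what remains has measure a multiple of $\nu$. Cut what remains into cells of measure $\nu$. These lie within $3\eta/10$ of the $i$th centre. Nothing is left over at the root, since $\mu(X)$ is a multiple of $\nu$.
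\end{proof}

Choose one point in each cell. Let $\Omega\subset X$ be the set of these points, and write $[x]$ for the cell containing $x$. If $E^+$ is the closed $\eta$-neighbourhood of a measurable set $E$, then
\begin{equation}\label{count}
\nu\,|\Omega\cap E|\le\mu(E^+),\qquad \mu(E)\le\nu\,|\Omega\cap E^+| .
\end{equation}

For $g\in G$ the matrix $\Theta_g(x,y)=\mu([x]g\cap[y])/\nu$ is doubly stochastic. By Birkhoff's theorem its support contains the graph of a permutation. Thus:

\begin{lem}\label{approx}
Every $g\in G$ is followed within $O(\eta)$ by some permutation of $\Omega$. The constant depends only on a compact set containing $g$.
\end{lem}

We also need a family of permutations which spreads each point evenly over a ball much larger than a cell.

\begin{lem}\label{spread}
Let $\eps\le r_0$ be sufficiently small, let $\delta=\eps/(100\dim G)$, and let $\eta\le\delta/3$. There are a uniform number $n\ge50$, elements $g_1,\dots,g_n\in B(\eps)$, and permutations $q_1,\dots,q_n$ of $\Omega$, such that:
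\begin{itemize}
\item $q_\ell$ follows $g_\ell$ within $O(\eta)$, with a constant depending only on $G$;
\item if $m(x,y)=|\{\ell: xq_\ell=y\}|$ and $d(x,x')\le\delta$, then
$$\sum_{y\in\Omega}\min\{m(x,y),m(x',y)\}\ \ge\ n/2 .$$
\end{itemize}
\end{lem}

\begin{proof}
Partition $B=B(\eps)$ into sets $E_1,\dots,E_I$ of positive measure and diameter at most $\eta$, independently of $\Gamma$. The matrix
$$\Theta^i=\frac1{\mu(B)}\int_{E_i}\Theta_g\,d\mu(g)$$
has all row and column sums equal to $\pi_i=\mu(E_i)/\mu(B)$. Take a uniform integer $n_0\ge\max\{50,\,10I\mu(B)/\nu\}$, and put $n_i=\lceil n_0\pi_i\rceil$ and $n=\sum n_i$. Then $n_0\le n\le n_0+I\le1.1\,n_0$.

By integrality of transportation polytopes, we can round each entry of $(n_i/\pi_i)\Theta^i$ up or down to an integer while keeping all row and column sums. By K\"onig's theorem the result is a sum of $n_i$ permutation matrices. Each of them follows a chosen point of $E_i$ within $O(\eta)$. Listing these permutations for all $i$ gives the $q_\ell$, and
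$$m(x,y)\ge n_0\sum_i\Theta^i(x,y)-I .$$

If $d(x,y)\le\eps-2\eta$, then $[y]\subset\xi B$ for every $\xi\in[x]$. Fubini's theorem gives $\sum_i\Theta^i(x,y)=\nu/\mu(B)$, so $m(x,y)\ge0.9\,n_0\nu/\mu(B)$. When $d(x,x')\le\delta$, this bound holds for both $x$ and $x'$ at every $y$ within $\eps-\delta-2\eta$ of $x$. By (\ref{count}) there are at least $\mu(B(\eps-2\delta))/\nu$ such $y$. For small $\eps$ we have $\mu(B(\eps-2\delta))\ge\frac34\mu(B)$. The sum is therefore at least $0.675\,n_0\ge n/2$.
\end{proof}

\section{Small permutations: factorisation}\label{sec:factor}

The two lemmas of this section write certain permutations as products. In both, the number of factors is an absolute constant. This is what allowed us to fix $k$ in advance.

Let $\cS$ be a finite set with maps $z,z':\cS\to\Omega$, and suppose every fibre of $z$ has $N\ge100$ elements. A permutation $F$ \emph{preserves} $z$ if $z(sF)=z(s)$ for all $s$.

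\begin{defn}
Distinct points $x,x'\in\Omega$ are \emph{linked} if there are at least $N/2$ disjoint pairs $(w,w')$ in $\cS$ with $z(w)=x$, $z(w')=x'$ and $z'(w)=z'(w')$.
\end{defn}

\begin{lem}\label{route}
Let $\tau$ be an involution of $\cS$ such that $z(s)$ and $z(s\tau)$ are equal or linked for every $s$. Then $\tau=F_1\cdots F_{50}$, where $F_j$ preserves $z$ for odd $j$ and preserves $z'$ for even $j$.
\end{lem}

\begin{proof}
The transpositions of $\tau$ which lie in a single fibre of $z$ form a permutation preserving $z$. Regard the others as the edges of a multigraph on $\Omega$, of degree at most $N$. Put $h=\lfloor N/10\rfloor$. Colour the edges greedily with 21 colours, so that each vertex has at most $h$ edges of each colour. This is possible because at most 10 colours are full at either end of an uncoloured edge.

Fix a colour. For each of its transpositions $(u\ v)$ in turn, choose $w,w'$ with
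$$z(w)=z(u),\qquad z(w')=z(v),\qquad z'(w)=z'(w').$$
We require $w,w'$ to differ from all points moved by this colour, and from all earlier choices for this colour. At most $2h$ points are forbidden in each of the two fibres, and $4h<N/2$, so there is a choice.

Now $\alpha=\prod(u\ w)(v\ w')$ preserves $z$, and $\beta=\prod(w\ w')$ preserves $z'$. Moreover $\alpha\beta\alpha=\prod(u\ v)$. Multiplying over the colours and merging adjacent factors which preserve $z$, we obtain an alternating product of at most 43 factors. Pad it with identities.
\end{proof}

A small permutation need not be a product of small involutions, since it may carry points around a homologically essential loop. The next lemma cancels a small permutation against a conjugate of its inverse.

\begin{lem}\label{frag}
Fix $S\in G$, $K\ge1$ and $0<\delta\le r_0$. The following holds for all $\eta$ below a uniform threshold. Let $p$ and $u$ be permutations of $\Omega$, where $p$ follows $S$ within $K\eta$ and $u$ is $K\eta$-small. Then the permutation $u\oplus p^{-1}u^{-1}p$ of $\Omega\times\{0,1\}$ is a product of eight $\delta$-small involutions.
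\end{lem}

\begin{proof}
Fix a path from $1$ to $S$ in $G$. Let $L\ge1$ be a Lipschitz constant for right multiplication by its points and their inverses, and put $\delta'=\delta/(10L)$. Choose points $1=H_0,\dots,H_m=S$ on the path with $d(H_i,H_{i+1})\le\delta'$. Assume $2K\eta\le\delta'$.

\smallskip
\emph{Reduction to a sparse permutation.} Let $\xi_1,\xi_2,\dots$ be a maximal $\delta'$-separated set in $X$. Divide $\Omega$ into blocks, by assigning $x$ to the first $j$ with $d(x,\xi_j)\le\delta'$. Let $Z\subset\Omega$ consist of the points within $K\eta$ of another block. Each $x\in Z$ satisfies $|d(x,\xi_j)-\delta'|\le K\eta$ for some $j$. A ball of radius $\delta$ meets a uniformly bounded number of these shells. So by (\ref{count}),
\begin{equation}\label{sparse}
\hbox{each ball of radius $\delta$ contains at most $o(1)/\nu$ points of $Z$,}
\end{equation}
where $o(1)\to0$ uniformly as $\eta\to0$.

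Choose a block-preserving permutation $u_0$ which agrees with $u$ at each $x$ for which $xu$ lies in the block of $x$. Write $u=u_0v$. Then $v$ is $3\delta'$-small. It moves only points which are $u$-images of points in other blocks, so it is supported in $Z$. We have
$$u\oplus p^{-1}u^{-1}p=(u_0\oplus1)\ (v\oplus p^{-1}v^{-1}p)\ (1\oplus p^{-1}u_0^{-1}p).$$
The cycles of the two outer factors have diameter at most $2L\delta'+2K\eta\le\delta$. Every permutation is a product of two involutions which preserve its cycles. So the outer factors need four $\delta$-small involutions in all.

\smallskip
\emph{The middle factor.} Define injections of $Z$ into $\Omega\times\{0,1\}$ by $\iota_0^+(x)=(x,0)$ and $\iota_m^-(x)=(xp,1)$. For $0<i<m$ choose further injections $\iota_i^+,\iota_i^-$, so that $\iota_i^\pm(x)$ lies within $\delta'$ of $xH_i$ and all the images are disjoint.

This can be done greedily. The $\delta'$-ball about $xH_i$ offers at least $\mu(B(\delta'/2))/\nu$ points. A point already used there is some $\iota_{i'}^\pm(x')$, with $x'$ within $2L\delta'$ of $xH_iH_{i'}^{-1}$. By (\ref{sparse}) there are at most $2(m+1)\,o(1)/\nu$ of these.

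For two of the injections, let $P(\iota,\iota')$ be the permutation
$$\iota(x)\mapsto\iota(xv),\qquad \iota'(x)\mapsto\iota'(xv^{-1}),$$
fixing all other points. It is the involution $\iota(x)\leftrightarrow\iota'(x)$ followed by the involution $\iota'(x)\leftrightarrow\iota(xv)$. If the subscripts of $\iota,\iota'$ differ by at most one, both involutions are $6L\delta'$-small, hence $\delta$-small. Finally,
$$v\oplus p^{-1}v^{-1}p=\prod_{i=0}^{m-1}P(\iota_i^+,\iota_{i+1}^-)\ \cdot\ \prod_{i=1}^{m-1}P(\iota_i^-,\iota_i^+),$$
because the two products cancel on every intermediate copy of $Z$. Within each product the supports are disjoint, so each is a product of two $\delta$-small involutions.
\end{proof}

\section{Finite actions of the model group: existence}\label{sec:exist}

We now prove Theorem \ref{action}. We omit $\rho$ from the notation.

Informally, we build a cover of $\Sigma$ in many layers. Over the $j$th boundary component, all layers follow the same closed curves. The layers are bent so that the even-numbered boundary components move relative to the odd-numbered ones, while $C$ stays fixed. Exchanging sheets along the shared curves then corrects the error in the relation $[S_0,C]=1$. The other relations are arranged at the end, by passing to a cover.

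\medskip
\noindent{\bf Step 1: bending.} For $1\le j\le k$ put $T_0=1$ and
$$T_j=A_1\cdots A_j,\qquad W_j=T_{j-1}A_jT_{j-1}^{-1},\qquad R_j=T_{j-1}S_jT_{j-1}^{-1}.$$
Then $T_j=W_j\cdots W_1$, and $R_j$ is an involution commuting with $W_j$. For $g\in G$ let $W_j(g)=W_j$ if $j$ is odd, and $W_j(g)=gW_jg^{-1}$ if $j$ is even. By flexibility there are smooth functions $B_1(g),B_2(g)$, defined for $g$ near $1$, such that $B_i(1)=B_i$ and
\begin{equation}\label{bend}
W_k(g)\cdots W_1(g)\,[B_1(g),B_2(g)]=C .
\end{equation}

Take $\eps$ small enough for this and for Lemma \ref{spread}, and put $\delta=\eps/(100\dim G)$. The scale $\eta\le\delta/3$ will be fixed in Step 3. Write $p\approx g$ if $p$ follows $g$ within $O(\eta)$, and $p\sim g$ if it does so within $O(\eps)$. All implied constants depend only on $G$ and $\rho$.

\medskip
\noindent{\bf Step 2: layers.} Let $g_\ell,q_\ell$, for $1\le\ell\le n$, be given by Lemma \ref{spread}. Put
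$$\cS=\Omega\times\{1,\dots,n\}\times\{0,1\},\qquad z(x,\ell,i)=x,\qquad z'(x,\ell,i)=xq_\ell .$$
The fibres of $z$ have $N=2n\ge100$ elements. By Lemma \ref{spread}, distinct points of $\Omega$ within distance $\delta$ are linked. A permutation of $\Omega$ which depends on $\ell$ will be regarded as a permutation of $\cS$, acting on each layer $\Omega\times\{(\ell,i)\}$.

By Lemma \ref{approx}, choose permutations of $\Omega$
$$w_j\approx W_j,\qquad r_j\approx R_j,\qquad p\approx S_0,\qquad b_1\approx B_1(g_\ell),\qquad b_2\approx B_2(g_\ell).$$
Only $b_1$ and $b_2$ depend on $\ell$. Fix $\sigma\in\{0,1\}$; this step and the next are carried out once for each value of $\sigma$, with the same $w_j$ and $r_j$. Define
$$\zeta_j=\begin{cases}r_j^\sigma& j\hbox{ odd},\\ q_\ell\, r_j^\sigma& j\hbox{ even},\end{cases}
\qquad e_j=\zeta_jw_j\zeta_j^{-1},\qquad t_j=e_j\cdots e_1,\qquad c=t_k[b_1,b_2],$$
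with $t_0=1$. Since $R_j$ commutes with $W_j$, we have $e_j\approx W_j(g_\ell)$ on the layers with index $\ell$. By (\ref{bend}),
$$c\approx C\qquad\hbox{on every layer.}$$
Thus the layers differ from one another by $O(\eps)$, yet they all follow $C$ with the much better accuracy $O(\eta)$.

\medskip
\noindent{\bf Step 3: the relation $[S_0,C]=1$.} Let $P$ act as $p$ on the layers with $i=0$, and as $p^{-1}$ on those with $i=1$. Then $P\approx S_0$, because $S_0^2=1$. Consider
$$\varphi=PcP^{-1}c^{-1}.$$
On the layer $(\ell,0)$ this is $u=pcp^{-1}c^{-1}$, and $u\approx1$ because $S_0$ commutes with $C$. On the layer $(\ell,1)$ it is $p^{-1}cpc^{-1}=p^{-1}u^{-1}p$.

Now fix a uniform $\eta$ small enough for Lemma \ref{frag}. Applying that lemma for each $\ell$, we write $\varphi$ as a product of eight $\delta$-small involutions of $\cS$. Lemma \ref{route} applies to each of them. Since $k=8\cdot50$,
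$$\varphi=F_1\cdots F_k,$$
where $F_j$ preserves $z$ for odd $j$ and $z'$ for even $j$. In both cases $F_j\sim1$, and $F_j$ preserves the map $s\mapsto z(s\zeta_j)$.

Take two copies $\cS^{\sigma,+}$ and $\cS^{\sigma,-}$ of $\cS$. Let the free group $\pi$ act on them by sending $B_i$ to $b_i$, and $A_j$ to
$$a_j^+=t_{j-1}^{-1}F_je_jt_{j-1},\qquad a_j^-=t_{j-1}^{-1}e_jt_{j-1}$$
respectively. Then $b_i\sim B_i$ and $a_j^\pm\sim T_{j-1}^{-1}W_jT_{j-1}=A_j$. By induction on $j$,
$$a_1^+\cdots a_j^+=F_1\cdots F_jt_j,\qquad a_1^-\cdots a_j^-=t_j .$$
Therefore $C$ acts as $\varphi c=PcP^{-1}$ on $\cS^{\sigma,+}$, and as $c$ on $\cS^{\sigma,-}$. Let $S_0$ exchange the two copies, by $P:\cS^{\sigma,+}\to\cS^{\sigma,-}$ and its inverse. This involution follows $S_0$ within $O(\eta)$, and it commutes exactly with the action of $C$.

The correction has not changed the curves followed by the other boundary components. Indeed, define $y_j:\cS^{\sigma,\pm}\to\Omega$ by $y_j(s)=z(s\,t_{j-1}^{-1}\zeta_j)$. Its fibres have $N$ elements. Using $e_j\zeta_j=\zeta_jw_j$, we find
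$$y_j(sa_j^+)=z(s\,t_{j-1}^{-1}F_j\zeta_j)\,w_j=z(s\,t_{j-1}^{-1}\zeta_j)\,w_j .$$
The same computation without $F_j$ applies to $a_j^-$. Hence
\begin{equation}\label{wire}
y_j(sa_j^\pm)=y_j(s)\,w_j,\qquad d\bigl(y_j(s),\ z(s)\,T_{j-1}^{-1}R_j^\sigma\bigr)=O(\eps).
\end{equation}

\medskip
\noindent{\bf Step 4: the relations $[S_j,A_j]=1$.} Let $\cU$ be the disjoint union of the four $\pi$-sets $\cS^{\sigma,\pm}$. It determines a finite cover of $\Sigma$, whose boundary circles are the cycles of $C$ and of the $A_j$. Every component of this cover has positive genus. By (\ref{wire}), each $A_j$-cycle covers a $w_j$-cycle, with some degree $e\le N$. We first make all these degrees equal.

Put $Q=2\cdot N!$. Assign to each $C$-cycle the identity of the symmetric group on $Q$ letters. Assign to each $A_j$-cycle of degree $e$ a product of $2e$ disjoint cycles of length $N!/e$. All these permutations are even, and every even permutation is a commutator in the symmetric group \cite{Or}. Using one handle to satisfy the surface relation, we obtain a $Q$-fold cover of each component, possibly disconnected, with the assigned boundary monodromies.

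This gives a $\pi$-set $\cV$ with a $Q$-to-one equivariant map to $\cU$. Pull back $z$, $y_j$ and $\sigma$ to $\cV$. Over each $C$-cycle the cover is trivial, so $S_0$ lifts to an involution of $\cV$ commuting with $C$.

Every $A_j$-cycle in $\cV$ now covers its $w_j$-cycle with degree exactly $N!$. Over each point of $\Omega$, the map $y_j$ has $2NQ$ preimages with $\sigma=0$ and $2NQ$ with $\sigma=1$. So the $A_j$-cycles over a given $w_j$-cycle can be paired off, those with $\sigma=0$ against those with $\sigma=1$. Two paired cycles admit an $A_j$-equivariant bijection preserving $y_j$. Let $S_j$ act by these bijections and their inverses.

This is an involution commuting with $A_j$. If it exchanges $v$ and $v'$, where $v$ has $\sigma=0$, then (\ref{wire}) shows that $z(v)T_{j-1}^{-1}$ and $z(v')T_{j-1}^{-1}R_j$ are within $O(\eps)$. As $T_{j-1}^{-1}R_jT_{j-1}=S_j$, the involution follows $S_j$ within $O(\eps)$.

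All relations of (\ref{pres}) now hold, so $\Lambda$ acts on $\cV$. Property 1 holds with $O(\eps)$ in place of $\eps$, which suffices because $\eps$ can be decreased. The map $z:\cV\to\Omega$ is exactly $4NQ$-to-one, where $N$ and $Q$ are uniform and $\nu$ has a uniform lower bound. Properties 2 and 3 follow from Lemma \ref{cells} and (\ref{count}). This proves Theorem \ref{action}. \qed

\section{Pseudo-orbits are quasi-Fuchsian}\label{sec:qf}

\begin{defn}
An \emph{$\eps$-pseudo-orbit} of $\rho$ is a map $\Phi:\Lambda\to G$ with $d(\Phi(\lambda A),\Phi(\lambda)\rho(A))\le\eps$ for all $\lambda\in\Lambda$ and $A\in\cA$.
\end{defn}

Let $\cV$ be given by Theorem \ref{action}, with $\eps$ small in terms of $r_0$ and $\rho$. Put
$$\tilde\cV=\{(v,h)\in\cV\times G:\ \Gamma h=z(v)\},$$
and write $h(\tilde v)$ for the second coordinate. The group $\Gamma$ acts freely on the left.

For $A\in\cA$ define $(v,h)A=(vA,h')$, where $h'$ is the unique lift of $z(vA)$ within $\eps$ of $h\rho(A)$. A defining relator of $\Lambda$, or a word $AA^{-1}$, sends $(v,h)$ to $(v,\gamma h)$ with $d(\gamma h,h)=O(\eps)$. Thickness forces $\gamma=1$. So $\Lambda$ acts on $\tilde\cV$, commuting with $\Gamma$. Each $\tilde v$ gives an $\eps$-pseudo-orbit $\Phi(\lambda)=h(\tilde v\lambda)$.

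Let $\Lambda_v$ be the stabiliser in $\Lambda_0$ of the point $v$ below $\tilde v$. It is a closed surface group, whose index in $\Lambda_0$ is at most $|v\Lambda|$. For $\lambda\in\Lambda_v$ write $\tilde v\lambda=\gamma_\lambda\tilde v$. Then
\begin{equation}\label{hom}
\lambda\mapsto\gamma_\lambda\ \hbox{ is a homomorphism }\Lambda_v\to\Gamma,\qquad \Phi(\lambda\lambda')=\gamma_\lambda\Phi(\lambda').
\end{equation}

For the rest of this section and the next, $G=PSL_2(\C)$ and $\rho$ is the inclusion. Fix $o\in\H^2\subset\H^3$, and identify $\partial\Lambda$ with $\partial\H^2$.

\begin{lem}\label{qi}
There is an absolute constant $\kappa$ with the following property. For every $\theta>0$, if $\eps$ is small enough and $\Phi$ is an $\eps$-pseudo-orbit, then:
\begin{itemize}
\item $\lambda\mapsto\Phi(\lambda)o$ is a $(\kappa,\kappa)$-quasi-isometric embedding of $\Lambda$ in $\H^3$;
\item its boundary map is an embedding of the circle, which is uniformly within $\theta$ of $\xi\mapsto\Phi(1)\xi$ in the visual metric from $\Phi(1)o$.
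\end{itemize}
\end{lem}

\begin{proof}
Given $R$, for small $\eps$ the points $\Phi(\lambda\lambda')o$ and $\Phi(\lambda)\lambda'o$ are within distance 1 whenever $\lambda'$ has word length at most $R$. The orbit map $\lambda\mapsto\lambda o$ is a quasi-isometric embedding. So the image of a geodesic of the Cayley graph is an $R$-local quasi-geodesic, with constants independent of $R$. For large $R$ it is a global quasi-geodesic with fixed constants, by the local-to-global principle \cite[Ch.~3]{CDP}. This proves the first claim, and the boundary map is therefore an embedding \cite[III.H.3.9]{BH}.

Let $1=\lambda_0,\lambda_1,\dots$ be a geodesic ray converging to $\xi$. The quasi-geodesics $\Phi(\lambda_i)o$ and $\Phi(1)\lambda_io$ are within distance 1 for $i\le R$. By stability of quasi-geodesics, their endpoints are within $\theta$ when $R$ is large.
\end{proof}

By (\ref{hom}) and Lemma \ref{qi}, the torsion-free group $\Lambda_v$ embeds in $\Gamma$ as a convex cocompact, hence quasi-Fuchsian, surface group. Choose one $v$ in each $\Lambda$-orbit of $\cV$. The total genus of the resulting surfaces is at most $|\chi(\Lambda_0)|\,|\cV|$, and so at most $C(r)\vol(M)$.

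\section{The dual cube complex has bounded dimension}\label{sec:cube}

We now prove Theorem \ref{main}. Fix a small absolute constant $\theta$, and then $\eps$ depending only on $r$. Each $\Lambda$-orbit in $\tilde\cV$ has as limit set a Jordan curve $J\subset S^2_\infty$. These curves form a countable $\Gamma$-invariant family $\mathcal J$, consisting of the translates of the limit sets of our surfaces.

\medskip
\noindent{\bf The walls.} Let $J\in\mathcal J$ have complementary discs $\Delta,\Delta'$. Put $u_J(y)=\omega_y(\Delta)-\omega_y(\Delta')$, where $\omega_y$ is the visual probability measure from $y\in\H^3$. This is a non-constant harmonic function, defined up to sign. Its zero set has measure zero, so there is an orbit $\Gamma y_0\subset\H^3$ which misses the zero sets of all the $u_J$.

The sign of $u_J$ defines a wall in $\Gamma y_0$. Its two sides accumulate on the closures of $\Delta$ and $\Delta'$. Hence the wall determines $J$. Let $Y$ be the dual cube complex; the finiteness condition is checked below.

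Seen from a point far from its convex hull, $J$ lies in a round disc of visual measure at most $1/4$, and then $|u_J|\ge1/2$. So the zero set of $u_J$ lies in the open $R_1$-neighbourhood $U_J$ of the hull, for an absolute constant $R_1$. The set $U_J$ is convex.

By Lemma \ref{qi}, every point of $U_J$ is within an absolute distance of a point $h(\tilde v)o$ from the corresponding orbit. The elements $h\in G$ with $ho$ in a given ball form a left translate of a fixed compact set. Property 3 of Theorem \ref{action} therefore gives
\begin{equation}\label{dens}
\hbox{each ball of radius $5$ meets at most $D=D(r)$ of the sets $U_J$.}
\end{equation}
In particular, only finitely many walls separate any two points.

\medskip
\noindent{\bf Dimension.} Suppose $U_J$ and $U_{J'}$ are disjoint. They are then separated by a plane. The function $u_J$ has constant sign on the closed half-space containing $U_{J'}$, and $u_{J'}$ has constant sign on the other closed half-space. One of the four sign combinations is thus absent, and the walls do not cross.

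Hence a finite family of pairwise crossing walls gives pairwise intersecting convex sets $U_1,\dots,U_m$. We recall why these all meet one ball of radius 4. Fix $y\in\H^3$, and let $x_i$ be the point of $\overline U_i$ nearest to $y$. Number the sets so that $x_1$ is farthest from $y$.

Take $w\in U_1\cap U_i$. In the triangles $yx_1w$ and $yx_iw$, the angles at $x_1$ and $x_i$ are at least $\pi/2$, unless the triangle degenerates. So $x_1$ and $x_i$ are within distance less than 1 of points $x_1',x_i'$ of $[y,w]$. We have $d(y,x_i')\le d(y,x_1')+2$, so $x_1'$ is within 2 of $[x_i',w]$. By convexity this segment lies within 1 of $U_i$. Thus $d(x_1,U_i)<4$.

By (\ref{dens}), $m\le D$. Therefore $\dim Y\le D$.

\medskip
\noindent{\bf The number of cubes.} Choose a $1$-dense subset of $M$ with at most $C(r)\vol(M)$ points. The walls through a maximal cube cross pairwise. So their sets $U_J$ all meet the ball of radius 5 about a lift of one of these points. A maximal cube is determined by its walls, so by (\ref{dens}) there are at most $2^DC(r)\vol(M)$ orbits of maximal cubes. Each has at most $3^D$ faces. After enlarging $C(r)$, we have the stated bound on the number of orbits of cubes.

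\medskip
\noindent{\bf Freeness.} Let $y,y'\in\Gamma y_0$, and let $x\in[y,y']$ be at distance at least 1 from both ends. Choose $h\in G$ with $ho=x$ and $h\H^2$ perpendicular to $[y,y']$. By property 2 of Theorem \ref{action}, some $h(\tilde v)$ is within $\eps$ of $h$.

View the sphere from $x$, with the circle $h\,\partial\H^2$ as equator. By Lemma \ref{qi}, the curve $J$ belonging to $\tilde v$ has a parametrisation within $2\theta$ of that of the equator. So $J$ separates the two polar caps outside the $2\theta$-neighbourhood of the equator. For small $\theta$, one cap has visual measure greater than $1/2$ from $y$, and the other has visual measure greater than $1/2$ from $y'$. Thus the wall of $J$ separates $y$ from $y'$.

Points $x$ spaced at distance 3 give curves in disjoint annuli, and hence distinct walls. So at least $d(y,y')/3-1$ walls separate $y$ from $y'$. Consequently every non-trivial element of $\Gamma$ has unbounded orbits in $Y$, and the action is free.

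A free action with finitely many orbits of cubes is proper and cocompact. The quotient is a non-positively curved cube complex with fundamental group $\Gamma$, so it is homotopy equivalent to $M$. This proves Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{virt}]
The group $\pi_1M$ is residually finite, and has finitely many conjugacy classes of translation length at most 2. So $M$ has an orientable finite cover with injectivity radius at least 1. Take $D_0=D(1)$.
\end{proof}

\section{Other Lie groups}

We now prove Theorem \ref{lattice}. It is classical for $PSL_2(\R)$, so let $G$ be any other group as in its statement, with Lie algebra $\mathfrak g$.

\medskip
\noindent{\bf A Fuchsian representation.} There is a non-trivial homomorphism to $G$ from one of $SL_3(\R)$, $SU(2,1)$ and $PSL_2(\C)$.

Indeed, if the restricted root system has rank at least 3, or has type $A_2$ or $G_2$, then $\mathfrak g$ contains $\mathfrak{sl}_3(\R)$ \cite[\S7]{BT}. By the classification, each remaining algebra either contains $\mathfrak{su}(2,1)$, or is one of $\mathfrak{so}(1,q)$, $\mathfrak{so}(2,q)$ with $q\ge3$, or $\mathfrak{so}(5,\C)$. The subalgebras $\mathfrak{sl}_3(\R)$ and $\mathfrak{su}(2,1)$ integrate to the stated groups, because $SL_3(\C)$ is simply connected. The orthogonal groups contain $SO_0(1,3)\cong PSL_2(\C)$.

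Each of the three groups contains $SO(2,1)\cong PGL_2(\R)$ as an algebraic subgroup. We obtain a non-trivial algebraic homomorphism $PGL_2(\R)\to G$. Let $\rho_0$ be its restriction to $\Lambda$.

\medskip
\noindent{\bf A flexible perturbation.} Put $C_0=\rho_0(C)$. Let $\mathfrak z$ be the fixed space of the semisimple operator ${\rm Ad}\,C_0$, and $Z$ the corresponding connected subgroup. In $PGL_2(\C)$, the reflection $S_0$ lies in the Zariski closure of $\langle C\rangle$. Hence $\rho_0(S_0)$ centralises $Z$.

Since $\mathfrak g=\mathfrak z+(1-{\rm Ad}\,C_0)\mathfrak g$, the map $(g,x)\mapsto gxC_0g^{-1}$ from $G\times Z$ to $G$ is a submersion at $(1,1)$. So every element near $C_0$ commutes with a conjugate of $\rho_0(S_0)$ close to $\rho_0(S_0)$. We may therefore perturb the images of $B_1,B_2$ arbitrarily, adjust that of $S_0$, and keep the other generators fixed, without violating (\ref{pres}).

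The pairs in $G\times G$ with a common non-zero fixed vector in $\mathfrak g$ form an analytic subset. It is proper, because some pair generates a dense subgroup \cite{Ku}. Thus flexible homomorphisms $\rho$ exist arbitrarily close to $\rho_0$.

\medskip
\noindent{\bf Injectivity.} The group $\rho_0(\Lambda)$ acts cocompactly on a totally geodesic hyperbolic plane in the symmetric space of $G$. Let $o$ be a point of this plane. All its oriented geodesics have the same Cartan type. So geodesics of the Cayley graph map to Morse quasi-geodesics, in the sense of Kapovich--Leeb--Porti, with fixed parameters. The same is true of their perturbations by distance at most 1.

The local-to-global theorem of \cite{KLP} states that, for given Morse parameters, there is $R$ such that every $R$-local Morse quasi-geodesic is a quasi-geodesic, with constants depending only on those parameters. The first part of the proof of Lemma \ref{qi} now applies unchanged. It gives $\eps_0>0$ such that $\lambda\mapsto\Phi(\lambda)o$ is a quasi-isometric embedding for every $\eps_0$-pseudo-orbit $\Phi$ of $\rho_0$.

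Choose a flexible $\rho$ within $\eps_0/2$ of $\rho_0$ on $\cA$, and apply Theorem \ref{action} with a small $\eps\le\eps_0/2$. The pseudo-orbits of Section \ref{sec:qf} are then $\eps_0$-pseudo-orbits of $\rho_0$. So the homomorphism (\ref{hom}) embeds the closed surface group $\Lambda_v$ in $\Gamma$, with undistorted image. \qed

\section{Cubings and cusps}

Two questions are not answered here. Our constant $D_0$ is very large, since the correction in Section \ref{sec:exist} needs many nearly parallel sheets which are free to cross. We do not know whether $D_0$ can be lowered to 3, as it could be if every closed hyperbolic 3-manifold had a finite cover with a cubing. We have also not treated the cusped manifolds of \cite{Ai}, for which the finite model of Section \ref{sec:finite} is not available.

\end{document}
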